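# Gal's conjecture, and the Singer conjecture for virtually special manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gal's conjecture: the $h$-polynomial of every flag simplicial sphere, and more generally of every flag $\mathbb F_2$-homology sphere, is $\gamma$-positive. This includes the Charney–Davis conjecture in all dimensions. We first prove the Singer conjecture on $L^2$-Betti numbers, in a stronger mod 2 form, for closed aspherical manifolds with virtually compact special fundamental group. We then assemble the mod 2 $L^2$-cohomology of all links of a flag sphere into a pure free resolution, whose Boij–Söderberg inequalities are Gal's inequalities.

## 1. Introduction

Foata and Schützenberger [FS, Théorème 5.6] proved that the Eulerian polynomial $A_n(t)$ is a nonnegative combination of the polynomials $t^j(1+t)^{n-1-2j}$. They used this to explain the sign and the meaning of $A_n(-1)$. Now $A_n(t)$ is the $h$-polynomial of a flag sphere, namely the barycentric subdivision of the boundary of a simplex. The conjectures of Gal and of Charney and Davis say that flagness alone forces both the expansion and the sign.

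A finite simplicial complex is *flag* if every set of pairwise adjacent vertices is a face. A $(d-1)$-dimensional complex $\Delta$ is an *$\mathbb F_2$-homology sphere* if, for every face $\sigma$ including $\emptyset$, the link $\operatorname{lk}\sigma$ has the reduced $\mathbb F_2$-homology of $S^{d-1-|\sigma|}$. Every triangulated sphere and every integral generalized homology sphere has this property. By the Dehn–Sommerville relations there are unique integers $\gamma_j(\Delta)$ with
$$h_\Delta(t):=\sum_{\rho\in\Delta}t^{|\rho|}(1-t)^{d-|\rho|}=\sum_{j=0}^{\lfloor d/2\rfloor}\gamma_j(\Delta)\,t^j(1+t)^{d-2j}.$$

For flag spheres with $d$ even, Charney and Davis [CD] conjectured that $\gamma_{d/2}=(-1)^{d/2}h_\Delta(-1)\ge0$. Gal [Ga] conjectured that all the $\gamma_j$ are nonnegative.

**Theorem A.** *If $\Delta$ is a flag $\mathbb F_2$-homology sphere, then $\gamma_j(\Delta)\ge 0$ for all $j$.*

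Thus both conjectures hold. The case $j=2$ is the lower bound theorem for flag spheres. It says that the numbers $f_0$ of vertices and $f_1$ of edges satisfy
$$f_1\ge(2d-3)f_0-2d(d-2).$$

The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension. Call a group *compact special* if it is the fundamental group of a compact connected nonpositively curved cube complex with a combinatorial local isometry to the Salvetti complex of a right-angled Artin group [HW].

**Theorem B.** *Let $X$ be a closed aspherical $d$-manifold whose fundamental group has a compact special subgroup of finite index. Then $b^{(2)}_j(\widetilde X)=0$ for $2j\neq d$. In particular, if $d$ is even, then $(-1)^{d/2}\chi(X)\ge0$.*

This covers the manifolds associated with right-angled Coxeter groups. By Agol's theorem [Ag], it also covers every closed aspherical manifold whose fundamental group is hyperbolic and cocompactly cubulated.

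### Previous results

Davis and Okun [DO] proved the Singer conjecture for right-angled Coxeter groups when $d\le4$, and hence the Charney–Davis conjecture for $d=4$. Gal [Ga] deduced his conjecture for $d\le5$.

For $d\ge6$ both combinatorial conjectures were open. Gal's conjecture was known for particular families, including barycentric subdivisions (Karu [Ka]), Coxeter complexes (Stembridge [Stem]) and flag nestohedra (Volodin [Vo]); see the survey [At]. Leung and Reiner [LR] proved the Charney–Davis inequality for rational polytopes with locally convex normal fans. For general flag spheres even $\gamma_2\ge0$ was open. The best edge bound I know is that of Novik and Zheng [NZ]:
$$f_1\ge\bigl(d+\tfrac12-o(1)\bigr)f_0-\tbinom{d+1}2\qquad(d\to\infty).$$

Avramidi, Okun and Schreve [AOS] showed that the mod $p$ analogue of the Singer conjecture fails for right-angled Coxeter groups for every odd prime $p$. The case $p=2$ remained open; see [RB] for a recent reduction. Theorem 4.1 below proves it.

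### Outline

Throughout, $k=\mathbb F_2$, and unadorned tensor products are over $k$. The proof has three steps.

1. If $H^p(G;M\otimes M)=0$ for $p\le2i$, then $H^i(G;M)=0$ (§2). This uses Steenrod's cup-$l$ products. Squaring in characteristic 2 was suggested by the van Kampen obstruction and by the anisotropy theorem of Papadakis and Petrotou [PP].
2. If $G$ is compact special and $\mathcal D$ is the universal division ring of $kG$, then $\operatorname{Tor}^{kG}_j(\mathcal D,\mathcal D)=0$ for $j>0$ (§3). This uses theorems of Cohn and Jaikin-Zapirain, and amalgams of division rings as in [FSP]. Together with Step 1 and Poincaré duality it gives Theorem B (§4).
3. Vanishing for all links of $\Delta$ produces a free resolution with quadratic differentials (§5). The construction was suggested by the partition complex of [AY]. The method of Eisenbud and Schreyer [ES] then gives Theorem A (§6).

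## 2. Tensor squares detect cohomology

**Proposition 2.1.** *Let $G$ be a group, $M$ a $kG$-module and $i\ge0$. Give $M\otimes M$ the diagonal action. If $H^p(G;M\otimes M)=0$ for all $p\le 2i$, then $H^i(G;M)=0$.*

*Proof.* By induction on $i$, we may assume that $H^p(G;M)=0$ for $p<i$.

Let $\tau$ exchange the factors of $M\otimes M$, and put $\nu=1+\tau$, so that $\nu^2=0$. Choose a basis $(e_r)$ of $M$ and define
$$q:\ker\nu\to M,\qquad q\Bigl(\sum a_{rs}\,e_r\otimes e_s\Bigr)=\sum a_{rr}e_r .$$
Then $\ker q=\operatorname{im}\nu$. Since $k=\mathbb F_2$, we have $q(m\otimes m)=m$. The tensors $m\otimes m$ span $\ker\nu$, so $q$ is $G$-equivariant.

Let $C_*$ be the normalized chain complex over $k$ of the simplicial set $EG$. It is a free $kG$-resolution of $k$. Put
$$A^p=\operatorname{Hom}_{kG}(C_p,M\otimes M),\qquad B^p=\operatorname{Hom}_{kG}(C_p,M),$$
with coboundary $\delta$. Apply $\nu$ and $q$ to cochains pointwise. Both commute with $\delta$. Since $C_p$ is free, the kernel of $q:\ker(\nu|_{A^p})\to B^p$ is $\nu A^p$. For $y\in B^p$, let $y^{[2]}\in A^p$ take the value $y(s)\otimes y(s)$ on each simplex $s$. Then $\nu y^{[2]}=0$ and $q(y^{[2]})=y$.

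On $A=\bigoplus_{p\ge0}A^p$ the operator $D=\delta+\nu$ satisfies $D^2=0$. Let $x\in B^i$ be a cocycle. We show that $x$ is a coboundary.

*A $D$-cycle.* Steenrod [St] constructed natural maps $\nabla_l:C_n\to(C\otimes C)_{n+l}$, for $l\ge0$, such that
$$\partial\nabla_l+\nabla_l\partial=(1+T)\nabla_{l-1}.$$
Here $T$ exchanges the factors and $\nabla_{-1}=0$. On an $n$-simplex $s$ they satisfy $\nabla_ns=s\otimes s$, and $\nabla_ls=0$ for $l>n$. By naturality they are $G$-equivariant.

For $m\le 2i$ define $P_m=(x\otimes x)\circ\nabla_{2i-m}\in A^m$, and put $P_m=0$ for $m>2i$. Then $P_m=0$ for $m<i$, and $P_i=x^{[2]}$. Since $(x\otimes x)\partial=0$ and $(x\otimes x)T=\tau(x\otimes x)$, we have $\delta P_{m-1}=\nu P_m$ for all $m$. Hence $P=\sum_mP_m$ satisfies $DP=0$.

*It is a $D$-boundary.* The top component of a $D$-cycle is a $\delta$-cocycle. If its degree is at most $2i$, then by hypothesis it equals $\delta e$ for some $e$, and adding $De$ lowers the top degree. Repeating this gives $P=Db$ for some $b=\sum_p b_p\in A$.

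*Removing the low components of $b$.* If $i=0$, then $P_0=\nu b_0$, so $x=q(P_0)=0$. Let $i>0$, and suppose that $b_r=0$ for all $r<p$, where $p<i$. This holds initially with $p=0$. In degrees $p$ and $p+1$ the equation $Db=P$ reads
$$\nu b_p=0,\qquad \delta b_p+\nu b_{p+1}=P_{p+1}.$$
Therefore $\delta q(b_p)=q(P_{p+1})$. If $p=i-1$, this says that $x$ is a coboundary, as required.

If $p<i-1$, then $q(b_p)$ is a cocycle. So $q(b_p)=\delta y$ for some $y\in B^{p-1}$, with $y=0$ if $p=0$. Then $q(b_p+\delta y^{[2]})=0$, so $b_p+\delta y^{[2]}=\nu e$ for some $e\in A^p$. Replace $b$ by $b+Dy^{[2]}+De$. We still have $Db=P$, and now $b_r=0$ for all $r\le p$. After finitely many such steps we reach $p=i-1$. ∎

## 3. Vanishing of $\operatorname{Tor}(\mathcal D,\mathcal D)$

### 3.1. Facts about division rings

A *division $R$-ring* is a ring homomorphism from $R$ to a division ring $\mathcal D$. It is *epic* if the image generates $\mathcal D$ as a division ring. It is *universal* if it is epic and inverts every square matrix over $R$ that some division $R$-ring inverts. We use three known facts.

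**(F1)** [Co2, §7.2] An epic division $R$-ring $R\to\mathcal D$ is a ring epimorphism. Thus two ring homomorphisms out of $\mathcal D$ that agree on $R$ are equal, $\mathcal D\otimes_R\mathcal D=\mathcal D$, and $R$-linear maps between $\mathcal D$-modules are $\mathcal D$-linear. Two epic division $R$-rings that invert the same square matrices are isomorphic as $R$-rings.

**(F2)** [Co1, §5.3; Co2, §7.5] Let $\Gamma$ be a coproduct $\mathcal D_1*_{\mathcal D_0}\mathcal D_2$ of division rings over a common division subring, or a skew Laurent polynomial ring over a division ring. Then $\Gamma$ is a free ideal ring. Consequently it has a universal division $\Gamma$-ring $\mathcal U$, and $\mathcal U$ is a universal localization of $\Gamma$. The latter means that a ring homomorphism $\Gamma\to R'$ extends to $\mathcal U$ whenever it inverts every square matrix over $\Gamma$ that $\mathcal U$ inverts.

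**(F3)** [JZ] Let $G$ be residually torsion-free nilpotent and let $F$ be a field. Choose a bi-invariant order on $G$, and let $F((G))$ be the Malcev–Neumann division ring of series with well-ordered support. The division subring $\mathcal D_{FG}$ generated by $FG$ is the Hughes-free division ring of $FG$. It is a universal division $FG$-ring.

Write $\mathcal D_G=\mathcal D_{kG}$. For $H\le G$, the division subring of $\mathcal D_G$ generated by $kH$ is $\mathcal D_H$. By the uniqueness in (F1), the map $g\mapsto g^{-1}$ extends to an anti-automorphism $a\mapsto\bar a$ of $\mathcal D_G$.

### 3.2. A combination theorem

Call $G$ *stably flat* if it is residually torsion-free nilpotent and
$$\operatorname{Tor}_j^{kG}(\mathcal D_G,\mathcal D_G)=0\qquad\text{for all } j>0.$$

For residually torsion-free nilpotent $G$, let $T_G=\mathcal D_G\otimes\mathcal D_G$ with the action $g(a\otimes b)=ga\otimes gb$. Applying $a\mapsto\bar a$ to the first factor gives, for every $H\le G$,
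$$H_j(H;T_G)\cong\operatorname{Tor}_j^{kH}(\mathcal D_G,\mathcal D_G).\tag{1}$$

**Lemma 3.1.** *Let $H$ be a stably flat subgroup of a residually torsion-free nilpotent group $G$. Then:*

(a) *$H_j(H;T_G)=0$ for $j>0$.*

(b) *$\operatorname{Ext}^1_{kH}(M'',M')=0$ for all left $\mathcal D_H$-modules $M',M''$.*

*Proof.* On either side, $\mathcal D_G$ is a direct sum of copies of $\mathcal D_H$. So (a) follows from (1).

For (b), let $Q_*$ be a free $kH$-resolution of $M''$. The module $M''$ is a direct sum of copies of $\mathcal D_H$. By stable flatness and (F1), $\mathcal D_H\otimes_{kH}Q_*$ is therefore a free $\mathcal D_H$-resolution of $M''$. Hence $\operatorname{Ext}^1_{kH}(M'',M')=\operatorname{Ext}^1_{\mathcal D_H}(M'',M')=0$. ∎

**Proposition 3.2.** *A residually torsion-free nilpotent group $G$ is stably flat in each of the following cases.*

(i) *$G=A*_CB$, with $A,B,C$ stably flat.*

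(ii) *$G=K\rtimes\mathbb Z$, with $K$ stably flat.*

(iii) *$G$ is a directed union of stably flat subgroups.*

(iv) *$G$ is an HNN extension of $A$ over $C$, with $A,C$ stably flat.*

*Proof.* Write $\mathcal D=\mathcal D_G$.

(i) The Mayer–Vietoris sequence
$$H_j(A;T_G)\oplus H_j(B;T_G)\to H_j(G;T_G)\to H_{j-1}(C;T_G)$$
and Lemma 3.1(a) give the vanishing for $j\ge2$. It remains to treat $j=1$.

Put $\Gamma=\mathcal D_A*_{\mathcal D_C}\mathcal D_B$. There are natural maps $kG\to\Gamma\to\mathcal D$. We claim that $\Gamma\to\mathcal D$ is the universal division $\Gamma$-ring $\mathcal U$ of (F2).

The ring $\mathcal U$ is epic over $kG$, because $\mathcal D_A$ and $\mathcal D_B$ are generated as division rings by $kA$ and $kB$. A square matrix over $kG$ that is inverted by $\mathcal D$ is inverted by $\mathcal U$, by universality of $\mathcal U$ over $\Gamma$. The converse holds by (F3). So (F1) gives an isomorphism $\mathcal U\cong\mathcal D$ over $kG$. By (F1) again, it is compatible with the maps from $\mathcal D_A$ and $\mathcal D_B$. This proves the claim.

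Now let
$$0\to M'\to E\to M''\to0\tag{2}$$
be an exact sequence of left $kG$-modules in which $M'$ and $M''$ are $\mathcal D$-modules. We show that it splits.

By Lemma 3.1(b) it splits over $kA$ and over $kB$. So the actions of $kA$ and $kB$ on $E$ extend to $\mathcal D_A$ and $\mathcal D_B$. By (F1), these extensions agree on $\mathcal D_C$, and (2) is a sequence of $\Gamma$-modules.

Take an $n\times n$ matrix over $\Gamma$ that is inverted by $\mathcal D$. It acts bijectively on $(M')^n$ and on $(M'')^n$, hence on $E^n$. So it becomes invertible over $\operatorname{End}_k(E)$. By the claim and (F2), the homomorphism $\Gamma\to\operatorname{End}_k(E)$ extends to $\mathcal D$. By (F1), the sequence (2) is then a sequence of $\mathcal D$-modules, so it splits.

Since $\operatorname{Hom}_k(\mathcal D,k)$ is a left $\mathcal D$-module, we conclude that
$$\operatorname{Hom}_k\bigl(\operatorname{Tor}^{kG}_1(\mathcal D,\mathcal D),k\bigr)\cong\operatorname{Ext}^1_{kG}\bigl(\mathcal D,\operatorname{Hom}_k(\mathcal D,k)\bigr)=0 .$$

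(ii) The Wang sequence $H_j(K;T_G)\to H_j(G;T_G)\to H_{j-1}(K;T_G)$ gives the vanishing for $j\ge2$.

Let $t$ generate $\mathbb Z$. Conjugation by $t$ in $\mathcal D$ restricts to an automorphism $\alpha$ of $\mathcal D_K$. Put $\Gamma=\mathcal D_K[t^{\pm1};\alpha]$. As in (i), $\Gamma\to\mathcal D$ is the universal division $\Gamma$-ring. In a sequence (2), the action of $kK$ on $E$ extends to $\mathcal D_K$ by Lemma 3.1(b). The identity $tat^{-1}=\alpha(a)$ holds in $\operatorname{End}_k(E)$ for $a\in kK$, hence for all $a\in\mathcal D_K$ by (F1). So (2) is a sequence of $\Gamma$-modules, and the proof ends as in (i).

(iii) Group homology commutes with directed unions. Apply Lemma 3.1(a) and (1).

(iv) Let $t$ be the stable letter, and let $K$ be the kernel of the map $G\to\mathbb Z$ that kills $A$ and sends $t$ to $1$. Then $K$ is the directed union of the subgroups $\langle t^iAt^{-i}:|i|\le n\rangle$. Each of these is obtained from $A$ by successively amalgamating copies of $A$ over copies of $C$. Apply (i), then (iii), then (ii). ∎

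**Theorem 3.3.** *Compact special groups are stably flat.*

*Proof.* Let $G=\pi_1X$, with $X$ as in the definition of a compact special group. Then $G$ embeds in a right-angled Artin group, so it is residually torsion-free nilpotent [DK].

We induct on the number of cubes of $X$. If $X$ is a point, there is nothing to prove. Otherwise choose a hyperplane. It is embedded and two-sided [HW]. The hyperplane, and the one or two components of the complement of its open carrier, are compact nonpositively curved cube complexes with fewer cubes than $X$. Each maps to $X$ by a local isometry. So their fundamental groups inject into $G$ and are compact special, and they are stably flat by induction. By van Kampen's theorem, $G$ is an amalgam or an HNN extension of these groups. Apply Proposition 3.2. ∎

## 4. The Singer conjecture

Say that $G$ *satisfies mod 2 Poincaré duality in dimension $d$* if $H^j(G;M)\cong H_{d-j}(G;M)$ for all $j$ and all $kG$-modules $M$.

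**Theorem 4.1.** *Let $G$ be a compact special group that satisfies mod 2 Poincaré duality in dimension $d$. Then $H^j(G;\mathcal D_G)=0$ and $H_j(G;\mathcal D_G)=0$ whenever $2j\ne d$.*

*Proof.* Write $\mathcal D=\mathcal D_G$. By duality, (1) and Theorem 3.3,
$$H^p(G;\mathcal D\otimes\mathcal D)\cong\operatorname{Tor}^{kG}_{d-p}(\mathcal D,\mathcal D)=0\qquad\text{for }p<d.$$
Proposition 2.1 gives $H^j(G;\mathcal D)=0$ for $2j<d$.

The anti-automorphism of $\mathcal D$ identifies $H_j(G;\mathcal D)$ with $\operatorname{Tor}_j^{kG}(\mathcal D,k)$. The latter is a $\mathcal D$-vector space whose dual is $H^j(G;\mathcal D)$. So $H_j(G;\mathcal D)$ vanishes if and only if $H^j(G;\mathcal D)$ does. Poincaré duality now gives the vanishing for $2j>d$. ∎

**Proof of Theorem B.** $L^2$-Betti numbers are multiplicative under finite covers, so we may assume that $G=\pi_1X$ is compact special. It satisfies mod 2 Poincaré duality in dimension $d$, and $\mathbb Z$ has a finite free $\mathbb ZG$-resolution.

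The $L^2$-Betti numbers of $G$ are its Betti numbers over $\mathcal D_{\mathbb QG}$ (see [JL], and [FSP, §1]). By Theorem 4.1, it suffices to show that they are at most the Betti numbers over $\mathcal D_G$. For this it suffices to show that a square matrix over $\mathbb ZG$ inverted by $\mathcal D_G$ is inverted by $\mathcal D_{\mathbb QG}$. Indeed, each differential then has rank over $\mathcal D_{\mathbb QG}$ at least as large as its rank over $\mathcal D_G$.

Let $\Lambda=\varprojlim_n(\mathbb Z/2^n)((G))$. This ring is 2-adically complete, it has no 2-torsion, and $\Lambda/2\Lambda=k((G))$ is a division ring. So every nonzero element of $\Lambda$ is a power of 2 times a unit, and $\Lambda[1/2]$ is a division $\mathbb QG$-ring. Our matrix is invertible over $\Lambda/2\Lambda$, hence over $\Lambda$. By (F3) it is invertible over $\mathcal D_{\mathbb QG}$.

The inequality for $\chi$ follows from $\chi(X)=\sum_j(-1)^jb_j^{(2)}(\widetilde X)$. ∎

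## 5. A pure resolution attached to a flag sphere

Let $\Delta$ be a flag $\mathbb F_2$-homology sphere of dimension $d-1$ with vertex set $V$. Each link $\operatorname{lk}\sigma$ is a full subcomplex of $\Delta$, and is a flag $\mathbb F_2$-homology sphere of dimension $d-|\sigma|-1$.

### 5.1. The Davis complex

We recall a standard construction [Da, Chapter 1]. Let
$$Z_\Delta=\bigcup_{\rho\in\Delta}[0,1]^\rho\times\{0,1\}^{V\setminus\rho}\subset[0,1]^V .$$
This is a connected cube complex in which every vertex link is $\Delta$. Since $\Delta$ is flag, $Z_\Delta$ is nonpositively curved, hence aspherical. Put $G=\pi_1Z_\Delta$ and $\mathcal D=\mathcal D_G$.

Reduction modulo $\mathbb Z$ maps $Z_\Delta$ to the Salvetti complex $\bigcup_{\rho\in\Delta}(\mathbb R/\mathbb Z)^\rho$. This map embeds each vertex link as a full subcomplex, so it is a local isometry. Thus $G$ is compact special.

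The link of a cube of type $\rho$ is $\operatorname{lk}\rho$. So $Z_\Delta$ is a closed polyhedral $\mathbb F_2$-homology $d$-manifold. It therefore satisfies Poincaré duality for all local systems of $k$-vector spaces, by the usual dual cell argument. Hence Theorem 4.1 applies to $G$. It applies equally to each $\pi_1Z_{\operatorname{lk}\sigma}$, in dimension $d-|\sigma|$.

Let $W$ be the right-angled Coxeter group generated by involutions $s_v$, $v\in V$, where $s_u$ and $s_v$ commute when $\{u,v\}\in\Delta$. For $\rho\in\Delta$ let $W_\rho=\langle s_v:v\in\rho\rangle\cong(\mathbb Z/2)^\rho$. Then $G$ is the kernel of $W\to(\mathbb Z/2)^V$. The cubes of type $\rho$ in the universal cover of $Z_\Delta$ are the cosets $wW_\rho$. The codimension-one faces of $wW_\rho$ are $wW_{\rho\setminus v}$ and $ws_vW_{\rho\setminus v}$, for $v\in\rho$.

Define
$$N=\{f:W\to\mathcal D\ :\ f(gw)=gf(w)\text{ for all }g\in G,\ w\in W\}.$$
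This is a right $\mathcal D$-vector space of dimension $\mu=2^{|V|}$. Define $\mathcal D$-linear operators on $N$ by
$$(Y_vf)(w)=f(w)+f(ws_v).$$
Then $Y_v^2=0$, and $Y_u$ commutes with $Y_v$ when $\{u,v\}\in\Delta$. For $\rho\in\Delta$ put $Y_\rho=\prod_{v\in\rho}Y_v$, with $Y_\emptyset=1$.

The group $W_\rho$ acts freely on $G\backslash W$, so $N$ is a free module over the group algebra of $W_\rho$ with coefficients in $\mathcal D$. Hence, for each $\rho\in\Delta$, there are elements $n_r\in N$ such that
$$\{Y_\alpha n_r:\ \alpha\subseteq\rho,\ 1\le r\le\mu2^{-|\rho|}\}\ \text{ is a $\mathcal D$-basis of }N.\tag{3}$$
In particular, $Y_\rho N$ has dimension $\mu2^{-|\rho|}$, and it consists of the $f\in N$ that are constant on each coset $wW_\rho$.

For $\sigma\in\Delta$ define a cochain complex $C_\sigma$ by
$$C_\sigma^p=\bigoplus_{\rho\supseteq\sigma,\ |\rho|=p}Y_\rho N ,$$
where $\rho$ runs over faces of $\Delta$. The differential has components $Y_v:Y_\rho N\to Y_{\rho\cup v}N$, for $v\notin\rho$ with $\rho\cup v\in\Delta$.

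**Lemma 5.2.** *$H^p(C_\sigma)=0$ unless $|\sigma|=d-2i$ and $p=d-i$ for some integer $i\ge0$.*

*Proof.* By the description of the cubes above, $C_\emptyset$ is the cellular cochain complex of $Z_\Delta$ with coefficients in the local system $\mathcal D$. Let
$$Z^\sigma=\{x\in Z_\Delta: x_v=\tfrac12\text{ for all }v\in\sigma\}.$$
It has one cell of dimension $|\rho|-|\sigma|$ for each cube of type $\rho\supseteq\sigma$, with the same incidences. Therefore $H^p(C_\sigma)=H^{p-|\sigma|}(Z^\sigma;\mathcal D)$.

Each component of $Z^\sigma$ is a copy of $Z_{\operatorname{lk}\sigma}$. Sliding the coordinates in $\sigma$ to $0$ moves the component onto a locally convex subcomplex of $Z_\Delta$. So its fundamental group $H$ injects into $G$. As a left $kH$-module, $\mathcal D$ is a direct sum of copies of $\mathcal D_H$. The component is a finite complex, so its cohomology commutes with direct sums. By Theorem 4.1, this cohomology vanishes unless $p-|\sigma|=(d-|\sigma|)/2$. ∎

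For $0\le i\le d/2$ put
$$\beta_i=\sum_{\sigma\in\Delta,\ |\sigma|=d-2i}\dim_{\mathcal D}H^{d-i}(C_\sigma).$$

**Lemma 5.3.** *For every $j$,*
$$\gamma_j(\Delta)=\frac{4^j}{\mu}\sum_{i\ge j}(-1)^{i-j}\binom ij\beta_i .$$

*Proof.* Put
$$\chi_\sigma=\sum_p(-1)^{p-|\sigma|}\dim_{\mathcal D} C^p_\sigma=\mu\sum_{\rho\supseteq\sigma}(-1)^{|\rho|-|\sigma|}2^{-|\rho|}.$$
Expand $x^{|\rho|}=2^{-|\rho|}\bigl((2x+1)-1\bigr)^{|\rho|}$ and use Lemma 5.2. This gives
$$\mu\sum_{\rho\in\Delta}x^{|\rho|}=\sum_{\sigma\in\Delta}\chi_\sigma(2x+1)^{|\sigma|}=\sum_i(-1)^i\beta_i(2x+1)^{d-2i}.$$
Substitute $x=t/(1-t)$ and multiply by $(1-t)^d$. Since $-(1-t)^2=4t-(1+t)^2$, we obtain
$$\mu\,h_\Delta(t)=\sum_i\beta_i\bigl(4t-(1+t)^2\bigr)^i(1+t)^{d-2i}.$$
Now apply the binomial theorem. ∎

For even $d$ this gives $\gamma_{d/2}=2^d\beta_{d/2}/\mu\ge0$, which is the Charney–Davis conjecture. The other $\gamma_j$ are alternating sums of the $\beta_i$. To control them we need relations between different links.

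### 5.4. The resolution

Let $S=\mathcal D[c_v:v\in V]$ be the polynomial ring in central variables of degree 1. As usual, $S(-a)$ is the free graded module with one generator in degree $a$.

**Proposition 5.5.** *There is a complex of graded free right $S$-modules*
$$0\to F_{\lfloor d/2\rfloor}\to\dots\to F_1\to F_0,\qquad F_i=S(-2i)^{\beta_i},$$
*that is exact at $F_i$ for every $i>0$.*

*Proof.* Write $c_\sigma=\prod_{v\in\sigma}c_v$. For $\rho\in\Delta$ define a $\mathbb Z^V$-graded $S$-submodule of the module $N[c^{\pm1}]$ of Laurent polynomials by
$$L_\rho=\sum_{\sigma\subseteq\rho}c_\sigma^{-1}\,(Y_\sigma N)[c].$$
By (3) it is free, with basis $c_\alpha^{-1}Y_\alpha n_r$. Let $L^p=\bigoplus_{|\rho|=p}L_\rho$, with differential given by the inclusions $L_\rho\subseteq L_{\rho\cup v}$. No signs are needed in characteristic 2.

*The complex $L$ is exact below degree $d$.* Fix a multidegree $a\in\mathbb Z^V$. If some $a_v<-1$, then $L$ is zero in multidegree $a$. Otherwise let $\sigma=\{v:a_v=-1\}$. Then
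$$(L_\rho)_a=\begin{cases}Y_\sigma N&\text{if }\sigma\subseteq\rho,\\0&\text{otherwise.}\end{cases}\tag{4}$$
If $\sigma\notin\Delta$, then $L_a=0$. If $\sigma\in\Delta$, then $L_a$ is the augmented cochain complex of $\operatorname{lk}\sigma$ with constant coefficients $Y_\sigma N$, with the face $\rho\setminus\sigma$ placed in degree $|\rho|$. Since $\Delta$ is an $\mathbb F_2$-homology sphere, the cohomology of $L_a$ lies in degree $d$.

*Reduction modulo the variables.* Let $\mathfrak m=(c_v:v\in V)$. By (4), $L_\rho/L_\rho\mathfrak m$ is nonzero only in the multidegrees of the monomials $c_\sigma^{-1}$ with $\sigma\subseteq\rho$. In that multidegree it equals
$$Y_\sigma N\Big/\sum_{v\in\rho\setminus\sigma}Y_{\sigma\cup v}N .$$
By (3), the operator $Y_{\rho\setminus\sigma}$ maps this quotient isomorphically onto $Y_\rho N$. Under these isomorphisms the inclusion $L_\rho\subseteq L_{\rho\cup v}$ induces $Y_v$. Hence
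$$L/L\mathfrak m\cong\bigoplus_{\sigma\in\Delta}C_\sigma ,$$
with $C_\sigma$ in internal degree $-|\sigma|$. By Lemma 5.2, $H^{d-i}(L/L\mathfrak m)$ has dimension $\beta_i$ and lies in internal degree $2i-d$. There is no other cohomology.

*Passing to a minimal complex.* Write the differentials of $L$ as matrices in homogeneous bases. A nonzero constant entry is a unit, and it allows us to split off a contractible summand $S(-a)\xrightarrow{\ \cong\ }S(-a)$. Repeat this until all entries lie in $\mathfrak m$. The resulting complex $L'$ is homotopy equivalent to $L$, so it is exact below degree $d$. The complex $L'/L'\mathfrak m$ has zero differential, so it equals $H^*(L/L\mathfrak m)$. Thus $(L')^{d-i}=S(d-2i)^{\beta_i}$. Put $F_i=(L')^{d-i}(-d)$. ∎

## 6. Proof of Gal's conjecture

Over a field, the next lemma is a special case of the theorem of Eisenbud and Schreyer on Betti tables [ES]. We need it over a division ring, so we give a direct proof by their method.

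**Lemma 6.1.** *Let $\mathcal D$ be a division $k$-algebra and $S=\mathcal D[c_v:v\in V]$. Let $0\to F_m\to\dots\to F_0$ be a complex of finitely generated graded free right $S$-modules with $F_i=S(-2i)^{\beta_i}$, exact at $F_i$ for $i>0$. Then for every $j\ge0$,*
$$\sum_{i\ge j}(-1)^{i-j}\binom ij\beta_i\ \ge\ 0 .$$

*Proof.* Introduce central variables $a_{v,I}$, for $v\in V$ and $I\subseteq\{0,\dots,j-1\}$. Let $K=k(a)$ be the rational function field in these variables. Let $\mathcal E$ be the Ore division ring of fractions of the Noetherian domain $\mathcal D[a]$. Then $K$ is a central subfield of $\mathcal E$, and $\mathcal E$ is flat over $\mathcal D[a]$.

Let $\mathbf P=(\mathbb P^1_K)^j$, with coordinates $[x_l:y_l]$ for $0\le l<j$. In the matrices of $F$, substitute for $c_v$ the section
$$\sum_Ia_{v,I}\prod_{l\in I}x_l\prod_{l\notin I}y_l$$
of $\mathcal O(1,\dots,1)$. This gives a complex $\mathcal F$ of quasi-coherent sheaves on $\mathbf P$, with terms
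$$\mathcal F_i=\mathcal O(-2i,\dots,-2i)\otimes_K\mathcal E^{\beta_i}$$
and right $\mathcal E$-linear differentials.

*The complex $\mathcal F$ is exact at $\mathcal F_i$ for $i>0$.* On a standard affine chart $\operatorname{Spec}K[\lambda]$, the complex is $F\otimes_S\mathcal E[\lambda]$. There $c_v$ maps to $a_{v,I_0}$ plus terms involving only $\lambda$ and the $a_{v,I}$ with $I\ne I_0$, where $I_0$ depends only on the chart. So $\mathcal D[a,\lambda]$ is a polynomial ring over $S$, and $\mathcal E[\lambda]$ is flat over $S$. This proves exactness.

Now twist by the line bundle
$$\mathcal L=\mathcal O(-1,1,3,\dots,2j-3),$$
and place $\mathcal F_i\otimes\mathcal L$ in cohomological degree $-i$. The twisted complex is quasi-isomorphic to a sheaf in degree $0$. So its hypercohomology $\mathbb H^n$ vanishes for $n<0$.

On the $l$-th factor of $\mathbf P$, the sheaf $\mathcal F_i\otimes\mathcal L$ has degree $2l-2i-1$. We apply the Künneth formula.

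- If $i<j$, the degree on the factor $l=i$ is $-1$, so the sheaf has no cohomology.
- If $i\ge j$, all the degrees are at most $-3$. The only cohomology is $H^j$, and its dimension over $\mathcal E$ is
$$\beta_i\prod_{l=0}^{j-1}(2i-2l)=2^j\,j!\binom ij\beta_i .$$

In the hypercohomology spectral sequence these groups lie in total degree $j-i\le0$. So $\mathbb H^n$ also vanishes for $n>0$. Taking Euler characteristics gives
$$2^j\,j!\sum_{i\ge j}(-1)^{i-j}\binom ij\beta_i=\dim_{\mathcal E}\mathbb H^0\ge0 .\qquad∎$$

**Proof of Theorem A.** Apply Lemma 6.1 to the complex of Proposition 5.5. By Lemma 5.3, $\gamma_j(\Delta)\ge0$ for every $j$. ∎

**Example.** Let $\Delta$ be an $n$-gon with $n\ge4$. Then $\beta_0=n\mu/4$ and $\beta_1=(n-4)\mu/4$. Lemma 5.3 gives $\gamma_0=1$ and $\gamma_1=n-4$, in agreement with $h_\Delta(t)=1+(n-2)t+t^2$.

**Scope.** Characteristic 2 is essential in §2, as the counterexamples of [AOS] require. So the argument does not address flag complexes that are homology spheres only over fields of other characteristics. Nor does it settle the Singer conjecture for arbitrary closed aspherical manifolds.
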